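# A blowup formula for Gromov–Witten invariants in all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\tilde X$ be the blowup of a smooth complex projective variety $X$ along a smooth subvariety $Z$ of codimension $r$. We prove that the total ancestor potential of $\tilde X$ is obtained from those of $X$ and $r-1$ copies of $Z$ by quantizing Iritani's genus-zero decomposition. No positivity or semisimplicity is assumed. We deduce that the failure of the Virasoro conjecture is measured by an additive function on the Grothendieck group of varieties. In particular, the conjecture holds for $\tilde X$ if and only if it holds for $X$ and $Z$, and it is birationally invariant for threefolds. The proof uses Seidel elements and shift operators.

## 1. Introduction

Throughout, $X$ is a connected smooth projective variety and $\iota:Z\hookrightarrow X$ is a connected smooth subvariety of codimension $r\ge2$. Let $\varphi:\tilde X\to X$ be the blowup, $D$ its exceptional divisor, and $\rho=c_1(N_{Z/X})$. Cohomology has complex coefficients and includes odd classes. Curve classes are taken modulo torsion.

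### Previous results

In genus zero, Iritani [I3] proved that the quantum $D$-module of $\tilde X$ decomposes into those of $X$ and $r-1$ copies of $Z$.

In higher genus, Maulik–Pandharipande [MP], Hu–Li–Ruan [HLR] and Fan [Fa] showed that the invariants of $\tilde X$ are determined by those of $X$ and $Z$ and by topological data. Their degeneration and localization recursions give no closed formula. Explicit identities are known under positivity or dimension hypotheses; see Lee–Yun [LY] and the references there. When all the theories are semisimple, the Givental–Teleman theorem [G1, Te] lifts genus-zero statements to all genera.

The Virasoro conjecture is known for semisimple targets [G1, Te], for curves [OP], and for Calabi–Yau varieties [Ge]. Coates–Givental–Tseng [CGT] proved that it holds for a split toric bundle if and only if it holds for the base. Two recent preprints of OpenAI show that it passes from a base to any projective bundle [O1], and that it holds for complete intersections in projective space [O2]. The latter proof includes a transfer, by degeneration, from a variety and bundles over the centre to the blowups arising in its induction. For Virasoro operators in relative theory, see [GWY].

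### New results

Put $J=\{*,0,\dots,r-2\}$, $Y_*=X$, and $Y_j=Z$ for $j\ne *$. Let $\Psi=(\Psi_j)_{j\in J}$ be Iritani's isomorphism and $t\mapsto(\varsigma_j(t))$ his change of variables. Write $\mathcal A_Y[u,v]$ for the total ancestor potential of $Y$ at $u$ with dilaton shift $zv$, and $\Psi^*$ for the Givental action. These are recalled in §2.

**Theorem A.** *In all genera, and with arbitrary insertions,*
$$\mathcal A_{\tilde X}[t,1]=\Psi(t)^*\prod_{j\in J}\mathcal A_{Y_j}\big[\varsigma_j(t),\Psi_j(t)1\big].$$

Thus each ancestor correlator of $\tilde X$ is a finite sum over stable graphs whose vertices carry correlators of $X$ or $Z$. The data $\Psi,\varsigma_j$ are computed from explicit initial values and the genus-zero invariants of $X$ and $Z$ [I3, §5.8].

**Theorem B.** *There is a group homomorphism $\delta:K_0(\mathrm{Var}_{\mathbb C})\to\mathbb Z$ with $\delta([\mathbb A^1]x)=\delta(x)$ and the following property. For every connected smooth projective $Y$ we have $\delta(Y)\ge0$, with equality if and only if $Y$ satisfies the Virasoro conjecture. In particular*
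$$\delta(\tilde X)=\delta(X)+(r-1)\delta(Z).$$

**Corollary C.** *For smooth projective varieties:*

1. *The Virasoro conjecture holds for $\tilde X$ if and only if it holds for $X$ and $Z$.*
2. *It holds for a variety with a $\mathbb C^*$-action if and only if it holds for every fixed component.*
3. *It holds for a Zariski locally trivial fibration whose fibre has an affine paving if and only if it holds for the base.*
4. *It is birationally invariant in dimension at most three. In particular it holds for all rational threefolds.*
5. *If it holds for all rational varieties, then it holds for all varieties.*

### Method

The starting point is the idea of [I1] that big equivariant quantum cohomology is governed by its Seidel elements and shift operators. We apply it to a master space whose fixed components are copies of $\tilde X$, $X$ and $Z$. Invertibility of the Seidel element forces every summand of the theory of $\tilde X$ to be Galois conjugate to the theory of $X$ or $Z$. The shift operator then forces the conjugating map to equal Iritani's $\Psi$.

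The localization formula of §3 follows Givental [G1] and [CGT]. The preprint [O1] uses that formula for $\mathbb P(E\oplus\mathcal O)$, together with the logarithm of the shift operator, to continue Virasoro constraints between fixed components. Here we transport the whole potential and identify the transport map. Adding extra projective directions to a master space is suggested by [CGLL].

## 2. Preliminaries

Degrees are complex degrees, so $\deg$ acts on $H^k$ by $k/2$. We write $u^{(k)}$ for the $H^{2k}$-component of $u$. Koszul signs are implicit.

### 2.1 Potentials

Let $H$ be a super vector space with a nondegenerate pairing $\eta$, with scalars extended to a $\mathbb Q$-algebra. A *potential with vacuum* $v\in H^{ev}[[z]]$ is a family of supersymmetric $n$-linear forms $\mathcal F_{g,n}$ on $H[[z]]$, for $n\ge1$ and $2g-2+n>0$, such that
$$\mathcal F_{g,n}(a_1z^{k_1},\dots,a_nz^{k_n})=0\quad\text{if }\textstyle\sum k_i>3g-3+n.\tag{1}$$
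We regard these forms as the derivatives at $zv$ of functions $\mathcal F_g$, and write $\mathcal A=\exp\sum\hbar^{g-1}\mathcal F_g$. Constant factors in $\mathcal A$ are thus ignored. A product of potentials is a potential on the direct sum.

A $z$-linear isomorphism $R:H[[z]]\to H'[[z]]$ is *unitary* if the adjoint of $R(-z)$ is $R(z)^{-1}$. For a potential $\mathcal A'$ on $H'$, put
$$R^*\mathcal A'(\mathbf f)=\big(e^{\frac\hbar2\partial_{B}}\mathcal A'\big)(R\mathbf f),\qquad B=\frac{(R(z_1)\otimes R(z_2))\eta^{-1}-\eta'^{-1}}{z_1+z_2}.\tag{2}$$
Here $\partial_B$ is the second derivative along the bivector $B$. This is Givental's quantization of $R^{-1}$ [G1]. Each coefficient is a finite sum over stable graphs, with $R$ on the legs and $B$ on the edges. We have $(R'R)^*=R^*R'^*$. If $\mathcal A'$ has vacuum $Rv$, then $R^*\mathcal A'$ has vacuum $v$.

Two operations change the vacuum, and both commute with $R^*$.

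* *Scaling* $v\mapsto cv$ multiplies $\mathcal F_{g,n}$ by $c^{2-2g-n}$.
* *Translation* $v\mapsto v+v'$ replaces $\mathcal F_{g,n}$ by $\sum_m\frac1{m!}\mathcal F_{g,n+m}(\,\cdot\,,(zv')^{\otimes m})$. By (1), this converges $I$-adically if $v'(0)\equiv0$ modulo an ideal $I$.

### 2.2 Gromov–Witten potentials

We use the convention $z=-\psi$ for insertions. Double brackets $\langle\!\langle\cdots\rangle\!\rangle_u$ denote correlators summed over curve classes and over any number of extra insertions of $u$.

For $u\in H^{ev}(Y)$, let $\mathcal A_Y[u,1]$ be the potential formed by the ancestor correlators. In these, $az^k$ is inserted as $(-\bar\psi)^k\mathrm{ev}^*a$, with $\bar\psi$ pulled back from $\overline{\mathcal M}_{g,n}$. Define $\mathcal A_Y[u,c(1+v')]$ by translating and then scaling. The dilaton equation makes this depend only on $c(1+v')$.

The potential does not depend on $u^{(0)}$. In a fixed curve class $\beta$, it depends on $u^{(1)}$ through $e^{u^{(1)}\cdot\beta}$. For dimension reasons it depends polynomially on the $u^{(k)}$ with $k\ge2$ and on the $H^{>0}$-part of $v'(0)$. These components therefore need not be small.

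The quantum connection is
$$\nabla_a=\partial_a+\tfrac1z\,a\star_u,\qquad \nabla_\xi=\xi Q\partial_Q+\tfrac1z\,\xi\star_u,\qquad \nabla_{z\partial_z}=z\partial_z+\mu-\tfrac1zE\star_u,$$
where $\xi\in H^2(Y)$, $\mu=\deg-\frac12\dim Y$ and $E=c_1(Y)+(1-\deg)u$. Its fundamental solution is
$$M_Y(u)a=a+\sum_i\Big\langle\!\!\Big\langle a,\frac{\phi_i}{z-\psi}\Big\rangle\!\!\Big\rangle_{0,u}\phi^i .$$
It is unitary, it intertwines $\nabla_a$ with $\partial_a$ and $\nabla_\xi$ with $\xi Q\partial_Q+\xi/z$, and $M_Y(u)1=1+u/z+O(z^{-2})$.

We use the ancestor–descendant formula [G1; CG, Appendix 2]. It says that $\mathcal A_Y[u,1]$ is obtained from the total descendant potential by quantizing $M_Y(u)^{-1}$. Explicitly, for stable $(g,n)$, the derivative of the genus-$g$ descendant potential at $\mathbf f$ in directions $a_1,\dots,a_n$ equals that of the ancestor potential at $[M_Y^{-1}\mathbf f]_+$ in directions $[M_Y^{-1}a_i]_+$. Here $[\ ]_+$ discards negative powers of $z$.

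### 2.3 Iritani's decomposition

Let $Q$ be the Novikov variable of $X$, let $t$ be coordinates on $H^{ev}(\tilde X)$, and put $\mathcal O=\mathbb C[q^{\pm1/(2r-2)}][[Q,t]]$. Weight a curve class $\beta$ in $\tilde X$ by $Q^{\varphi_*\beta}q^{-D\cdot\beta}$, and one in $Z$ by $Q^{\iota_*\beta}q^{-\rho\cdot\beta/(r-1)}$. The degrees are
$$\deg z=1,\qquad\deg q=r-1,\qquad\deg Q^d=c_1(X)\cdot d,$$
and coordinates on $H^{2k}$ have degree $1-k$. Put $\nu_j=e^{-2\pi i(j+1/2)/(r-1)}q^{1/(r-1)}$.

By [I3, Theorems 1.1 and 5.18, §5.8] and [I4], there are
$$\varsigma_j\in H^{ev}(Y_j)\otimes\mathcal O,\qquad \Psi\in\mathrm{Hom}\Big(H^*(\tilde X),\bigoplus_jH^*(Y_j)\Big)\otimes\mathcal O[[z]]$$
with the following properties.

**(D1)** $\Psi$ is even and unitary. It intertwines the quantum connection of $\tilde X$ with the pulled-back connections of the $Y_j$, in the directions $t,Q,q,z$. The map $(\varsigma_j)_j$ has invertible Jacobian. The series $\varsigma_j$, $\Psi_*$ and $\Psi_j$ $(j\neq*)$ are homogeneous of degrees $1$, $0$ and $-r/2$.

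**(D2)** At $Q=t=0$, modulo $H^{\ge4}$, we have $\varsigma_*\equiv0$ and $\varsigma_j\equiv(r-1)\nu_j+\frac{2\pi i}{r-1}(j+\frac12)\rho$. Thus $q^{-\rho\cdot\beta/(r-1)}e^{\varsigma_j^{(1)}\cdot\beta}=\nu_j^{-\rho\cdot\beta}$ there. At $Q=t=z=0$, the $H^0$-component of each $\Psi_j1$ is a unit.

**(D3)** At $Q=t=0$, the map $\Psi_*$ is $H^*(X)$-linear. For $j\ne*$, the map $\Psi_j$ is restriction to $D$ followed by an $H^*(Z)$-linear map.

**(D4)** $\Psi$ and the $\varsigma_j$ are equivariant for the torus acting on $H^{a,b}$ with weight $a-b$.

Property (D4) follows from [I4, Proposition 8]. Property (D3) is read off from the initial values in [I4, proof of Lemma 10]. Indeed, write a class on $\tilde X$ as $\varphi^*a$ plus its exceptional components $b_0,\dots,b_{r-2}\in H^*(Z)$. The formula for $\Psi_*$ is $H^*(X)$-linear by the projection formula. The formula for $\Psi_j$ is $H^*(Z)$-linear in $(a|_Z,b_0,\dots,b_{r-2})$, and up to sign these are the coordinates of the restriction to $D$.

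## 3. Localization and the shift operator

In this section $W$ is any smooth projective variety with an action of $T=\mathbb C^*$. Let $\lambda$ be the equivariant parameter and $\mathcal Q$ the Novikov variable, with $\deg\mathcal Q^\beta=c_1(W)\cdot\beta$. Fix a homogeneous $\mathbb C[\lambda]$-basis $\phi_i$ of $H_T^*(W)$, and let $\theta=\sum\theta^i\phi_i$, summed over the even basis elements.

Let $F$ be a fixed component. Write the equivariant Chern roots of its normal bundle as $\chi=a\lambda+\bar\chi$, and let $w_F=\sum a$ be the sum of the normal weights. Put
$$G_F=\prod_\chi\chi^{-1/2}\exp\Big(\frac{\chi-\chi\log\chi}z-\sum_{m\ge1}\frac{B_{2m}}{2m(2m-1)}\Big(\frac z\chi\Big)^{2m-1}\Big),$$
where the $B_{2m}$ are Bernoulli numbers. Then $G_F=c_Fe^{\ell_F/z}(1+O(\lambda^{-1}))$, with
$$c_F=\prod(a\lambda)^{-1/2},\qquad \ell_F=\sum\big(a\lambda-\chi\log(a\lambda)\big).$$
The coefficients of $M_W=M_W(\theta)$ are rational in $(\lambda,z)$. We expand them at $z=0$.

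**Proposition 3.1.** *There are classes $u_F\in\ell_F+H^{ev}(F)[\lambda^{\pm1}][[\mathcal Q,\theta]]$ and a unitary map $R=(R_F):H^*_T(W)\to\bigoplus_FH^*(F)$ over $\mathbb C[\lambda^{\pm1/2}][[\mathcal Q,\theta,z]]$ such that*
$$G_F\,M_W|_F=M_F(u_F)R_F,\tag{3}$$
$$\mathcal A_W[\theta,1]=R^*\prod_F\mathcal A_F[u_F,R_F1].\tag{4}$$
*The series $u_F-\ell_F$ and $c_F^{-1}R_F$ are homogeneous of degrees $1$ and $0$. At $\mathcal Q=\theta=0$, both $u_F-\ell_F$ and $c_F^{-1}R_F1-1$ are $O(\lambda^{-1})$.*

By the string and divisor equations, the factor $e^{\ell_F/z}$ occurs on both sides of (3) and can be cancelled.

*Proof.* We use virtual localization [GP]; see [MM, FL] for general $\mathbb C^*$-actions.

Consider a $T$-fixed stable map. Call a maximal connected subcurve mapping to $W^T$ a *vertex*. Every other component is a rational curve covering an orbit closure, with at most two special points; call it *moving*. At a node between a vertex and a moving component, the smoothing parameter has nonzero weight. Such a node therefore persists on its connected component of the fixed locus.

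By the normalization sequence, the localization contribution splits at such a node. The gluing factor is $\eta^{-1}/(z-\psi)$. Here $\eta$ is the pairing on $H^*(W^T)$ twisted by the inverse Euler class of the normal bundle, $-z$ is the cotangent class of the vertex, and $\psi$ is that of the other branch. Vertices carry the inverse-Euler-twisted theory of $W^T$, which we denote by $tw$. We cut only at nodes of this kind, so no assumption on the one-dimensional orbits is needed.

At a marking on a vertex, $\psi$ is nilpotent, so $1/(z-\psi)$ contains only negative powers of $z$. At a marking on a moving component, $\psi$ has nonzero weight, so $1/(z-\psi)$ is a power series in $z$.

*Step 1: genus zero.* Define $\epsilon(z)$ by $[zM_W1]_+=z+\epsilon(z)$. Then $\epsilon$ is $\theta$ plus the sum of all rational tails that can be attached to a vertex.

Likewise $[M_Wa]_+$ is $a$ plus the sum of all tails carrying one extra marking with insertion $a$. The polar part of $M_Wa$ is
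$$\sum_i\Big\langle\!\!\Big\langle[M_Wa]_+,\frac{\phi_i}{z-\psi}\Big\rangle\!\!\Big\rangle^{tw}_{0,\epsilon}\phi^i.$$
So $M_Wa$ is tangent to the twisted Lagrangian cone at the point over $z+\epsilon$.

By [G2], this tangent space is $M\cdot H^*(W^T)[[z]]$, where $M=M^{tw}(u)$ and $u=\sum_i\langle\!\langle1,\phi_i\rangle\!\rangle^{tw}_{0,\epsilon}\phi^i$. Moreover, the two-point functions with backgrounds $\epsilon$ and $u$ agree. Hence $P=M^{-1}M_W$ is a unitary power series in $z$, congruent to $1$ modulo $(\mathcal Q,\theta)$.

*Step 2: all genera.* Localize an ancestor correlator of type $(g,n)$. Call a vertex *essential* if it is not contracted to a point under stabilization in $\overline{\mathcal M}_{g,n}$. All moving components are contracted. The complement of the essential vertices therefore consists of genus-zero trees of three kinds:

* tails;
* legs, carrying one of the $n$ markings;
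* joints, attached to essential vertices at two points.

This gives a sum over stable graphs. The class $\bar\psi_i$ restricts to the ancestor class of the essential vertex at the point where the $i$th leg is attached. Summing over tails gives every vertex the background $\epsilon$.

Legs insert $[M_Wa]_+$ as a descendant. Joints insert the part of
$$\big((M_W(z_1)\otimes M_W(z_2))\eta^{-1}-\eta^{-1}\big)/(z_1+z_2)$$
that is nonnegative in both variables, since this expression is the two-point descendant function of $W$.

On a vertex moduli space, $\psi-\bar\psi$ is the boundary divisor where the marking lies on a contracted tree. Splitting along it, as in [CG, Appendix 2], converts a descendant insertion $b(z)$ into the ancestor insertion $[M^{-1}b]_+$. Since $M^{-1}$ preserves polar parts, legs become $Pa$ and joints become
$$\Big[\frac{(P\otimes P)\eta^{-1}-(M^{-1}\otimes M^{-1})\eta^{-1}}{z_1+z_2}\Big]_{++}=\frac{(P\otimes P)\eta^{-1}-\eta^{-1}}{z_1+z_2}.$$

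Finally, the twisted ancestor correlators with background $\epsilon$ are the derivatives of $\mathcal A^{tw}[u,1]$ at $[M^{-1}(z+\epsilon)]_+=zP1$. Indeed, on insertions $[M^{-1}b_i]_+$ both give the descendant correlator of the $b_i$ with background $\epsilon$, and $b\mapsto[M^{-1}b]_+$ is onto. Thus
$$\mathcal A_W[\theta,1]=P^*\mathcal A^{tw}[u,P1].$$

*Step 3: untwisting.* The quantum Riemann–Roch theorem [CG] says that the quantization of $G_F$ takes the twisted descendant potential of $F$ to the untwisted one, up to a constant. It also says that $G_F$ takes the twisted cone to the untwisted cone.

The factors $c_F$ and $e^{\ell_F/z}$ account for the scalar part $\prod(a\lambda)^{g-1-\bar\chi\cdot\beta}$ of the twisting class. After they are removed, all operators involved are congruent to $1$ modulo $(\lambda^{-1},\mathcal Q,u)$. Quantization is a projective representation on such operators.

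Comparing tangent spaces gives $G_FM^{tw}(u)|_F=M_F(u_F)P_F'$ with $P'_F$ a power series in $z$. The ancestor–descendant formula then gives
$$\mathcal A^{tw}[u,1]=P'^*\prod_F\mathcal A_F[u_F,P'_F1].$$
By homogeneity, all coefficients are Laurent polynomials in $\lambda^{1/2}$. We may therefore substitute the value of $u$ from Step 1 and translate the vacuum to $P1$. Now $R=P'P$ has the stated properties. ∎

By (3), $R$ intertwines the quantum connection of $W$ with the pulled-back connections of the $F$, in the directions $\theta$ and $\mathcal Q$.

For the rest of this section set $\theta=0$. We recall the properties of the shift operator [I1, §2.3; I2, Theorem 3.14 and its corollaries]. In the basis $\phi_i$, it has the form $\mathbb S=A(\lambda,z)e^{-z\partial_\lambda}$, with $A$ a homogeneous matrix over $\mathbb C[\lambda,z][[\mathcal Q]]$. It satisfies
$$M_W\mathbb S=\mathcal SM_W,\qquad \mathcal S|_F=\mathcal Q^{\beta_F}\prod_\chi\frac{\prod_{c\le0}(\chi+cz)}{\prod_{c\le-a}(\chi+cz)}\,e^{-z\partial_\lambda}.$$
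At $z=0$ it is quantum multiplication by the Seidel element $S$. The Seidel element $S'$ of the opposite action satisfies $S\star S'=\mathcal Q^{\beta_0}$. The classes $\beta_F$ and $\beta_0$ are sums of differences of section classes of fixed points. They therefore push forward to zero under any $T$-invariant morphism.

Put $b_F=\partial_\lambda(u_F-\ell_F^{(0)})$ and
$$f_F=\exp\frac{\ell_F^{(0)}(\lambda-z)-\ell_F^{(0)}(\lambda)}z=\prod_\chi(a\lambda)^a\cdot\big(1+O(z/\lambda)\big).$$
Define also $\mathcal G_W=z\partial_z+\lambda\partial_\lambda+\mu-z^{-1}c_1^T(W)\star$ in the basis $\phi_i$. For a $\lambda$-dependent point $u$ of $H^{ev}(F)$, define
$$\mathcal G_u=\nabla_{z\partial_z}+\lambda\big(\partial_\lambda+z^{-1}\partial_\lambda u\,\star_u\big).$$

**Proposition 3.2.** *We have*
$$R_F\,\mathbb S=\mathcal Q^{\beta_F}f_F\exp(-z\partial_\lambda-b_F\star)\,R_F,\qquad R_F\,\mathcal G_W=\mathcal G_{u_F}R_F.$$

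*Proof.* Each factor $G(\chi)$ of $G_F$ is the Stirling series of $\sqrt{2\pi}\,z^{-\chi/z-1/2}/\Gamma(1+\chi/z)$. Hence $G(\chi-z)=\chi G(\chi)$, and so $G_F\mathcal S=\mathcal Q^{\beta_F}e^{-z\partial_\lambda}G_F$. By (3),
$$R_F\mathbb S=\mathcal Q^{\beta_F}M_F(u_F)^{-1}e^{-z\partial_\lambda}M_F(u_F)R_F.$$
The first formula follows from $M_F^{-1}z\partial_\lambda M_F=z\partial_\lambda+\partial_\lambda u_F\star$.

Let $\mathsf D=c_1(W)\mathcal Q\partial_{\mathcal Q}$. By homogeneity, $R_F$ intertwines the operators $z\partial_z+\lambda\partial_\lambda+\mathsf D+\mu$ on the two sides, and
$$(\lambda\partial_\lambda+\mathsf D+\deg-1)u_F=-\sum\chi.$$
Also $R_F$ intertwines $\mathsf D+z^{-1}c_1^T(W)\star$ with $\mathsf D+z^{-1}(c_1^T(W)|_F+\mathsf Du_F)\star$. Subtracting gives the second formula. ∎

## 4. A master space that is Fano over $X$

### 4.1 Geometry

Put $N=r+1$ and
$$W=\mathrm{Bl}_{Z\times\{x_0=0\}}(X\times\mathbb P^N)\xrightarrow{\ \pi\ }X.$$
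Let $T$ act on $\mathbb P^N$ with tangent weights $a_i=N^2+i$, $1\le i\le N$, at $[1:0:\dots:0]$. Let $h$ be the equivariant class of $\{x_0=0\}$, and let $-p$ be that of the exceptional divisor.

Over $[1:0:\dots:0]$ the fixed locus is a copy of $X$. Over the $i$th coordinate point it consists of a copy $\tilde X_i$ of $\tilde X$ and a copy $Z_i$ of $Z$. Let $\rho_1,\dots,\rho_r$ be the Chern roots of $N_{Z/X}$. The normal Chern roots are as follows, where $m$ ranges over $\{1,\dots,N\}\setminus\{i\}$.

| $F$ | normal Chern roots | $w_F$ |
|---|---|---|
| $X$ | $a_1\lambda,\dots,a_N\lambda$ | $>0$ |
| $Z_i$ | $-a_i\lambda,\quad a_i\lambda+\rho_k\ (1\le k\le r),\quad (m-i)\lambda$ | $>0$ |
| $\tilde X_i$ | $-a_i\lambda-D,\quad (m-i)\lambda$ | $<0$ |

The signs follow from $r\geq2$ and $|\sum_m(m-i)|<a_i$. Call $X$ and the $Z_i$ the *positive* components. Each of them is embedded in $X$ by $\pi$.

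The classes $h$ and $h+p$ are $\pi$-globally generated, and no curve contracted by $\pi$ has degree zero on both. We have
$$c_1(W)-\pi^*c_1(X)=r(h+p)+2h.$$
So $c_1(W)$ is $\pi$-ample and has degree at least $2$ on every contracted curve.

Write $\mathcal Q^\beta=Q^{\pi_*\beta}x^{h\cdot\beta}y^{p\cdot\beta}$ and **specialize $x=y=1$**. Only finitely many effective $\beta$ have a given $\pi_*\beta$ and bounded $c_1(W)\cdot\beta$. By homogeneity this has two consequences.

* The coefficients of $\mathcal A_W$, of the quantum product of $W$, and of $\mathbb S$ are polynomials in $\lambda$.
* The coefficients of $R$, of $u_F-\ell_F$, and of the factors in (4) lie in the algebraically closed field $K$ of Puiseux series in $\lambda^{-1}$. Formula (4) and all the intertwining properties of $R$ persist.

Here coefficients are taken with respect to $Q,\theta,z$. We write $o(1)$ for elements of $K$ having only negative exponents. A superscript $\circ$ denotes the value at $Q=\theta=0$.

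The coefficient of $\mathcal Q^\beta$ in $(u_F-\ell_F)^{(k)}$ at $\theta=0$ is a multiple of $\lambda^{1-k-c_1(W)\cdot\beta}$. The same count applies to $R_F1$. Thus
$$u_F^\circ-\ell_F=o(1),\qquad c_F^{-1}R_F^\circ1|_{z=0}=1+o(1).\tag{5}$$

### 4.2 The Seidel element

Let $\mathsf A$ be the even quantum cohomology algebra of $W$ at $Q=\theta=0$. It is finite and free over $\mathbb C[\lambda]$. Let $\Bbbk\subset K$ be the algebraic closure of $\mathbb C(\lambda)$. The group $\mathrm{Gal}(\Bbbk/\mathbb C(\lambda))$ acts on the set of *characters*, that is, $\mathbb C[\lambda]$-algebra maps $\alpha:\mathsf A\to\Bbbk$.

At $z=0$, the map $R^\circ$ intertwines $\phi_i\star$ with $(\partial_{\theta^i}u_F)\star$. Hence $\phi_i\mapsto(\partial_{\theta^i}u_F)^\circ$ is an algebra isomorphism
$$\mathsf A\otimes K\cong\bigoplus_F\big(H^{ev}(F)\otimes K,\star_{u_F^\circ}\big).\tag{6}$$
So each character belongs to exactly one $F$. For positive $F$ the product in (6) is the cup product, and $F$ has a single character $\alpha_F$.

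**Lemma 4.1.** *Every character is Galois conjugate to $\alpha_F$ for some positive $F$.*

*Proof.* Since $\pi$ is $T$-invariant, $\mathcal Q^{\beta_0}$ and $\mathcal Q^{\beta_F}$ specialize to $1$. Thus $S$ is a unit of $\mathsf A$.

Consider the product of the $\alpha(S)$ over a Galois orbit. It lies in $\mathbb C(\lambda)$, and both it and its inverse are integral over $\mathbb C[\lambda]$. It is therefore a nonzero constant.

The matrix $b_F\star$ is $o(1)$ at $Q=0$. So if $\alpha$ belongs to $F$, Proposition 3.2 gives $\alpha(S)=C\lambda^{w_F}(1+o(1))$ with $C\in\mathbb C^*$. The exponents $w_F$ therefore sum to zero over each orbit. They cannot all be negative. ∎

### 4.3 Curves in the fibres of $\pi$

Let $U\subset X$ be open in the classical topology. Call an even operator on $H^*(W^T)$ *$U$-local* if it is compatible, under restriction, with an $H^*(U)$-linear operator on $H^*(W^T\cap\pi^{-1}U)$. These operators form a finite-dimensional $\mathbb C$-algebra.

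At $Q=0$ every stable map lies over a single point of $X$. So the coefficients of $M_W$, $M_F$ and the quantum products are given by correspondences supported on $W^T\times_XW^T$. Such correspondences are $U$-local.

Identify $H_T^*(W)$ with $H^*(W^T)$ over $\mathbb C(\lambda)$. By (3), *the coefficients of $R^\circ$ and of its inverse are $U$-local.*

Put $\kappa_F(\beta)=\exp(u_F^{\circ(1)}\cdot\beta)\in K^*$ for $\beta\in H_2(F,\mathbb Z)$.

**Lemma 4.2.** *We have $\kappa_X=1$ and $\kappa_{Z_i}(\beta)=\alpha_{Z_i}(p)^{-\rho\cdot\beta}$. Under (6), the $\tilde X_i$-component of $p$ is $-D+O(\lambda^{-2})$.*

*Proof.* Work at $Q=\theta=0$ and restore $x,y$. Since $R$ intertwines the connections in the Novikov directions, the $F$-components of $p$ and $h$ are
$$\mathbf p=p|_F+y\partial_yu_F,\qquad \mathbf h=h|_F+x\partial_xu_F.$$
Over an open set of $X$ where $F$ contains no contracted curves, (3) reads $G_FM_W1|_F=e^{u_F/z}R_F1$. There $u_F$ is the $z^{-1}$-coefficient of $\log(G_FM_W1|_F)$.

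Over $X\setminus Z$, the space $W$ is a product with $\mathbb P^N$. So $u_X$ and $u_{\tilde X_i}$ restrict there to scalars independent of $y$. Since $H^2(X)\to H^2(X\setminus Z)$ is injective, $u_X^{(1)}=0$. Also $y\partial_yu^{(0)}_{\tilde X_i}=0$, and the other components of $y\partial_yu_{\tilde X_i}$ are $O(\lambda^{-2})$ by the degree count before (5). This proves the first and last claims.

Now let $F=Z_i$. By deformation to the normal cone, $M_W1|_F$ is obtained from the corresponding series for the toric manifold
$$W_0=\mathrm{Bl}_{0\times\{x_0=0\}}(\mathbb C^r\times\mathbb P^N),$$
with the $\rho_k$ serving as equivariant parameters on $\mathbb C^r$. The toric divisors $\chi$ of $W_0$ are $p+\rho_k$, $-p$, $h+p$ and $h+a_m\lambda$.

Since $c_1\ge2$ on curves, the toric mirror theorem [I2; I1, §5] identifies $M_{W_0}1$ with the hypergeometric $I$-function, with trivial mirror map. Substitute $e^{u_F/z}R_F1$ into the hypergeometric equations and set $z=0$. This gives Batyrev's relations
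$$(\mathbf h+\mathbf p)\prod_k(\mathbf p+\rho_k)=-y\,\mathbf p,\qquad(\mathbf h+\mathbf p)\prod_{m=1}^N(\mathbf h+a_m\lambda)=x.$$

Let $\boldsymbol\chi$ be $\chi$ with $p,h$ replaced by $\mathbf p,\mathbf h$, and put $\tilde u=\sum_\chi(\boldsymbol\chi-\chi|_F\log\boldsymbol\chi)$. Differentiating in $x,y,\rho_k$ and using the relations gives
$$d\tilde u=(\mathbf p-p|_F)\,d\log y+(\mathbf h-h|_F)\,d\log x-\sum_k\log(\mathbf p+\rho_k)\,d\rho_k.$$
Thus $\tilde u$ and $u_F$ have the same derivatives in $x,y$. They also agree at $\mathcal Q=0$, so they are equal. The part of $u_F$ linear in the $\rho_k$ is therefore $-\rho\log\mathbf p^{(0)}$, and $\mathbf p^{(0)}$ specializes to $\alpha_F(p)$. ∎

## 5. Proof of Theorem A

### 5.1 Inserting Iritani's decomposition

Let $Y=\tilde X_1$. Put $q=-1/(a_1\lambda)$ and choose its roots in $K$. Then $\ell_Y^{(1)}=-D\log q$. So the $Y$-factor of (4) is the theory of $\tilde X$, with the Novikov variables of §2.3, at the point $t=u_Y-\ell_Y$. By (5), $t_0:=t^\circ$ is $o(1)$.

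We may substitute this $t$ into $\Psi$ and $\varsigma_j$. Indeed, by (D1) the coordinate $t^{(0)}$ occurs only as a summand of each $\varsigma_j$. Apart from that, homogeneity shows that each coefficient of $Q^dz^m$ is a power of $q$ times a power series in the quantities $q^{(k-1)/(r-1)}t^{(k)}$ with $k\ge1$. At $t_0$ these quantities are $o(1)$.

Set
$$u_j=\ell_Y^{(0)}+\varsigma_j-\frac{\rho\log q}{r-1},$$
omitting the last term for $j=*$. With this convention, curves in $Y_j$ are weighted only by their class in $X$.

By (D1), $\Psi$ splits the $Y$-summand of (6) into the local algebras $H^{ev}(Y_j)\otimes K$. Let $\alpha_j$ be their characters, and put $\kappa_j(\beta)=\exp(u_j^{\circ(1)}\cdot\beta)$. The eigenvalue of $-D\star$ on the $j$th summand is $q\partial_q\varsigma_j^{(0)}$. Thus (D2) and Lemma 4.2 give, for $j\ne*$,
$$\alpha_j(p)=\nu_j(1+o(1)),\qquad\kappa_j(\beta)=\nu_j^{-\rho\cdot\beta}(1+o(1)),\qquad\kappa_*(\beta)=1+o(1).\tag{7}$$

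By (D1) again, $\Psi^\circ$ intertwines $z\partial_\lambda+\partial_\lambda u_Y\star$ with $\bigoplus_j(z\partial_\lambda+\partial_\lambda u_j)$, and $\mathcal G_{u_Y}$ with $\bigoplus_j\mathcal G_{u_j}$.

At $Q=\theta=0$, the product on each $Y_j$ and each positive $F$ is the cup product. On each of these summands, Proposition 3.2 therefore turns $\mathbb S$ and $\mathcal G_W$ into operators of the form
$$\begin{aligned}\mathbb S_{u,s}&=s\exp\Big(\frac{u(\lambda-z)-u(\lambda)}z+\partial_\lambda u^{(0)}\Big)e^{-z\partial_\lambda},\qquad \frac{\partial_\lambda s}s=-\partial_\lambda^2u^{(0)},\\ \mathcal G_u&=z\partial_z+\lambda\partial_\lambda+\mu-z^{-1}\big(c_1+(1-\deg-\lambda\partial_\lambda)u\big).\end{aligned}\tag{8}$$
Here $u$ is $u_j^\circ$ or $u_F^\circ$, and $s\in K^*$. Shifts are defined by Taylor series. The exponent in (8) lies in the ideal $(z,H^{>0})$, so these operators make sense over any differential field extending $\mathbb C(\lambda)$.

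**Lemma 5.1 (rigidity).** *Over such a field, let $\gamma\in H^{ev}(F)[[z]]$ satisfy $\gamma(z)\gamma(-z)=1$. Suppose that*
$$\mathbb S_{u',s'}\,\gamma=\gamma\,\mathbb S_{u,s},\qquad\mathcal G_{u'}\,\gamma=\gamma\,\mathcal G_u.$$
*Then $\gamma=\pm1$ and $u'-u\in H^0\oplus H^2$.*

*Proof.* Put $\Delta=u'-u$ and $\partial=\partial_\lambda$. Reducing the first equation modulo $(z,H^{>0})$ gives $s=s'$. Hence $\partial^2\Delta^{(0)}=0$, and $\Delta^{(0)}$ drops out of that equation. Taking logarithms,
$$\frac{e^{-z\partial}-1}{\partial}\Big(\frac{\partial(\Delta-\Delta^{(0)})}z+\frac{\partial\gamma}\gamma\Big)=0.$$
The operator in front is $-z(1+O(z))$, which is injective. So $\partial\gamma=0$ and $\partial\Delta^{(k)}=0$ for $k\ge1$.

The second equation now reads
$$(z\partial_z+\deg)\gamma=z^{-1}\gamma\cdot(1-\deg-\lambda\partial)\Delta.$$
The left side has no pole, so both sides vanish. Thus $\Delta^{(k)}=0$ for $k\ge2$, and $\gamma$ is a scalar independent of $z$. Its square is $1$. ∎

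### 5.2 Galois transport

Let $v=R_Y1$ and $\mathcal B=(\Psi^{-1})^*\mathcal A_Y[u_Y,v]$. This is a potential on $\bigoplus_jH^*(Y_j)$ over $K[[Q,\theta]]$.

**Proposition 5.2.** *There are classes $\zeta_j\in H^2(Y_j)\otimes K$ with $\zeta_j=o(1)$ such that*
$$\mathcal B=\prod_j\mathcal A_{Y_j}[u_j+\zeta_j,\Psi_jv].$$

*Proof.* Fix $j$. By Lemma 4.1, $\alpha_j=\sigma_0\circ\alpha_F$ for some positive $F$ and some Galois automorphism $\sigma_0$.

*Step 1: extending $\sigma_0$.* Let $K_1=K(\log\lambda)$. Form $K_1\otimes_\Bbbk K_1$ with the identification $1\otimes a=\sigma_0(a)\otimes1$ for $a\in\Bbbk$. This ring is a domain, because $\Bbbk$ is algebraically closed. It carries the derivation $\partial_\lambda\otimes1+1\otimes\partial_\lambda$, because $\sigma_0$ commutes with $\partial_\lambda$.

Let $K'$ be its fraction field, containing $K_1$ as the first factor. The second factor gives an embedding $\sigma:K_1\to K'$ that extends $\sigma_0$ and commutes with $\partial_\lambda$. We apply $\sigma$ coefficientwise to series in $Q,\theta,z$. It fixes $\mathcal A_W$, $\mathbb S$, $\mathcal G_W$, the pairing and the quantum connection of $W$.

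Put $\Gamma=\sigma(R)\circ R^{-1}\circ(\Psi^{-1}\oplus\mathrm{id})$. The graph sums (2) are finite, so they commute with $\sigma$. Comparing (4) with its image under $\sigma$ gives
$$\mathcal B\cdot\prod_{F'\ne Y}\mathcal A_{F'}[u_{F'},R_{F'}1]=\Gamma^*\prod_{F'}\sigma\big(\mathcal A_{F'}[u_{F'},R_{F'}1]\big).\tag{9}$$
The unitary map $\Gamma$ intertwines the connections on the two sides in the directions $\theta$ and $Q$. Its value $\Gamma^\circ$ also intertwines the transforms of $\mathbb S$ and $\mathcal G_W$.

*Step 2: $\Gamma$ splits off a block.* A block $\Gamma'$ of $\Gamma$ between two summands satisfies
$$z\partial_{\theta^i}\Gamma'+C_i'\Gamma'-\Gamma'C_i=0,$$
where $C_i,C'_i$ are the multiplication operators in the two connections. Suppose the commuting families $(C_i^\circ)$ and $(C_i'^\circ)$ have disjoint joint spectra. Then suitable linear combinations $C,C'$ have disjoint spectra at $Q=\theta=0$, so $L\mapsto C'L-LC$ is invertible over $K'[[Q,\theta]]$. The lowest $z$-coefficient of $\Gamma'$ is in its kernel. Hence $\Gamma'=0$.

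In the source of $\Gamma$, the character $\alpha_j$ occurs only on $H^*(Y_j)$. In the target it occurs only on $H^*(F)$. On each of these it is the only character. Therefore $\Gamma=\gamma\oplus\Gamma''$, where $\gamma:H^*(Y_j)\to H^*(F)$ is a unitary isomorphism.

By the connection in the $Q$-direction, $\gamma^\circ$ commutes with cup product by an ample class $\xi$ of $X$. Comparing orders of nilpotency gives $\dim F=\dim Y_j$. So $\pi$ identifies $F$ with $Y_j$.

*Step 3: $\gamma^\circ=\pm1$.* Let $U$ be a tubular neighbourhood of $Y_j$ in $X$, so that $H^*(U)=H^*(Y_j)$. At $Q=0$, consider
$$H^*(Y_j)\xrightarrow{\ \Psi^{-1}\ }H^*(\tilde X)\longrightarrow H^*(\varphi^{-1}U).$$
At $t=0$ this map is $H^*(U)$-linear, by (D3) and taking adjoints. It is then linear for all $t$, by induction on the order in $t$ in the equation
$$z\partial_a\Psi^{-1}=\Psi^{-1}(\partial_a\varsigma\,\cup)-(a\star_t)\Psi^{-1},$$
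since $a\star_t$ is $U$-local.

The coefficients of $\sigma(R^\circ)(R^\circ)^{-1}$ are $U$-local by §4.3. Hence $\gamma^\circ$ is $H^*(F)$-linear, so it is multiplication by an even class. Lemma 5.1 gives
$$\gamma^\circ=\pm1,\qquad \sigma(u_F^\circ)-u_j^\circ\in H^0\oplus H^2.\tag{10}$$

*Step 4: $\gamma=\pm1$.* Put
$$M'=\sigma\big(e^{-u_F^\circ/z}M_F(u_F)\big),\qquad M=e^{-u_j^\circ/z}M_F(u_j).$$
Both are power series in $Q,\theta$ with coefficients polynomial in $z^{-1}$. Both equal $1$ at $z=\infty$ and at $Q=\theta=0$.

The series $g=M'\gamma M^{-1}$ satisfies $\partial_\theta g=0$ and $z\,\xi Q\partial_Qg+[\xi,g]=0$. For effective $d\ne0$, the operator $z(\xi\cdot d)+\mathrm{ad}\,\xi$ is invertible on Laurent series in $z$. So $g=g^\circ=\pm1$.

Then $\pm\gamma=M'^{-1}M$ is both a power series in $z$ and of the form $1+O(z^{-1})$. Hence $\gamma=\pm1$ and $M'=M$. Applying this equality to $1$ gives
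$$\sigma(u_F-u_F^\circ)=u_j-u_j^\circ.\tag{11}$$
Also $\sigma(R_F1)=\pm\Psi_jv$, by the definition of $\Gamma$.

*Step 5: the divisor component.* Since $\sigma_0\alpha_F=\alpha_j$, Lemma 4.2 and (7) give $\sigma(\kappa_F(\beta))=\kappa_j(\beta)(1+o(1))$. Thus
$$\sigma(\kappa_F(\beta))=\kappa_j(\beta)e^{\zeta_j\cdot\beta}\quad\text{for some }\zeta_j=o(1).\tag{12}$$

*Step 6: conclusion.* Only finitely many effective classes of $F$ lie over a given class of $X$. By §2.2, each coefficient of $\mathcal A_F[u_F,R_F1]$ is therefore a polynomial over $\mathbb C$ in the following quantities:

* the values of $\kappa_F$ and the $H^{\ge4}$-components of $u_F^\circ$;
* the coefficients of $u_F-u_F^\circ$ and of $R_F1$;
* the inverse of the scalar constant term of $R_F1$.

So (10)–(12) give
$$\gamma^*\sigma\big(\mathcal A_F[u_F,R_F1]\big)=\mathcal A_{Y_j}[u_j+\zeta_j,\Psi_jv].$$
The sign cancels because $(-1)^n(-1)^{2-2g-n}=1$.

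By (9) and Step 2, $\mathcal B$ is the product of this potential with a potential in the remaining variables. This holds for every $j$, which proves the proposition. ∎

### 5.3 The limit $\lambda\to\infty$

By (6), the map $\theta\mapsto u_Y-u_Y^\circ$ has surjective linear part. We can therefore substitute for $\theta$ a series over $K$ that makes $u_Y-u_Y^\circ$ a free formal variable, which we again call $t$.

Next translate the vacuum $v$ to its value at $z=Q=t=0$, and scale it. By (5) it becomes $1+v_1$, with $v_1\in H^{>0}(\tilde X)\otimes K$ and $v_1=o(1)$. In the conventions of §2.3, Proposition 5.2 becomes
$$\mathcal A_{\tilde X}[t_0+t,1+v_1]=\Psi^*\prod_j\mathcal A_{Y_j}\big[\varsigma_j+\zeta_j,\Psi_j(1+v_1)\big].\tag{13}$$
Here $\Psi$ and $\varsigma_j$ are evaluated at $t_0+t$ and $q=-1/(a_1\lambda)$. Neither side depends on $t_0^{(0)}$.

Now regard the coordinates of $t_0$, $v_1$ and $\zeta_j$ as formal variables. Grade them so that $t_0$ and $\zeta_j$ have total degree $1$ and $v_1$ has total degree $0$. Put $d=\dim X$, and give an insertion $az^k$ the weight $k+\mu(a)$.

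By the dimension axiom and (D1), the $(g,n)$-correlators of each potential in (13) are homogeneous of degree
$$\textstyle\sum(\text{weights})-(3-d)(g-1)-n(1-d/2).$$
For $Z$ this uses the fact that the vacuum has degree $-r/2$. The edge bivector has weight $-1$, so the graph sum is homogeneous of the same degree.

Fix homogeneous insertions and a monomial in $Q,t$. The corresponding coefficient of the difference of the two sides of (13) then has the form
$$q^e\,\Phi\Big(q^{\frac{k-1}{r-1}}t_0^{(k)},\ q^{\frac k{r-1}}v_1^{(k)},\ \zeta_j\Big)_{k\ge1,\ j\in J},$$
where $\Phi$ is a formal power series over $\mathbb C$. By (13), $\Phi$ vanishes at a point all of whose coordinates are $o(1)$. Hence $\Phi(0)=0$.

Thus (13) holds with $t_0=v_1=\zeta_j=0$. This is Theorem A. ∎

## 6. The Virasoro conjecture

### 6.1 Formulation

Let $Y$ be a connected smooth projective variety. In this section $\mu$ is the Hodge grading, equal to $a-\frac12\dim Y$ on $H^{a,b}$, and parameters $u$ lie in $\bigoplus_aH^{a,a}$. Put
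$$l_0=z\partial_z+\tfrac12+\mu-z^{-1}E\star_u,\qquad l_k=z^{-1}(zl_0)^{k+1}\quad(k\ge-1).$$

Let $l$ be an infinitesimally symplectic differential operator in $z$ that lowers the order in $z$ by at most one. Let $\hat l$ be its quadratic quantization [G1]. By (1), every Taylor coefficient of $\mathcal A^{-1}\hat l\mathcal A$ is a finite sum. We say that $l$ *preserves* $\mathcal A$ if $\mathcal A^{-1}\hat l\mathcal A$ is constant. We use three standard facts [G1; CGT, §§1–2].

* Quantization is covariant up to constants. So $l$ preserves $\mathcal A$ if and only if $R^{-1}lR$ preserves $R^*\mathcal A$.
* A direct sum $l'\oplus l''$ preserves $\mathcal A'\mathcal A''$ if and only if each summand preserves its own factor.
* The Virasoro conjecture for $Y$ holds if and only if every $l_k$ preserves $\mathcal A_Y[u,1]$.

For the last fact, conjugation by $M_Y(u)$ turns the $l_k$ into the operators whose quantizations are, up to constants, the Virasoro operators $L_k$. So the condition says that the descendant potential is a common eigenvector of the $L_k$. These span a perfect Lie algebra, so the eigenvalues vanish.

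### 6.2 The defect

Let $\Lambda_Y$ be the ring of finite sums of homogeneous series $\sum_\beta Q^\beta e^{u^{(1)}\cdot\beta}f_\beta$. Here $\beta$ is effective, and $f_\beta$ is a polynomial in the coordinates of $u$ outside $H^{1,1}$. This ring is a domain, and $l_0$ and $\mathcal A_Y[u,1]$ are defined over it. Let $\mathbb F\supset\Lambda_Y$ be an algebraically closed field.

Call an even idempotent $P\in\mathrm{End}(H^*(Y))\otimes\mathbb F[[z]]$ *good* if

* $P(z)$ is the adjoint of $P(-z)$;
* $P$ commutes with $l_0$;
* $Pl_k$ preserves $\mathcal A_Y[u,1]$ for all $k\ge-1$.

The idempotent $0$ is good. Define
$$\delta(Y)=\dim H^*(Y)-\max\{\operatorname{rank}P(0):P\text{ good}\}.$$
Then $\delta(Y)\ge0$, with equality if and only if $P=1$ is good. This is the Virasoro conjecture for $Y$. Extend $\delta$ additively over connected components.

The number $\delta(Y)$ does not depend on $\mathbb F$. Indeed, good idempotents of a given rank are the solutions of a system of polynomial equations in countably many unknowns. Over an uncountable algebraically closed field, such a system is solvable if it is solvable in an extension, by the Nullstellensatz.

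**Proposition 6.1.** $\delta(\tilde X)=\delta(X)+(r-1)\delta(Z)$.

*Proof.* Restrict $t$, and the ring $\mathcal O$, to $\bigoplus H^{a,a}(\tilde X)$. By (D1) and (D4), the series $s_j=\varsigma_j-\varsigma_j|_{Q=t=0}$ take values in $\bigoplus H^{a,a}(Y_j)$ and together form a new coordinate system. Moreover $\Psi$ intertwines $l_0$ for $\tilde X$ with the direct sum of the operators $l_0$ for the $Y_j$.

The evaluation maps $\Lambda_{\tilde X}\to\mathcal O$ and $\Lambda_{Y_j}\to\mathcal O$ are injective. For $\tilde X$, this holds because $\beta$ is determined by $\varphi_*\beta$ and $D\cdot\beta$. For $Y_j$, each coefficient of $Q^d$ is a finite sum of polynomials times distinct exponentials $e^{s_j^{(1)}\cdot\beta}$. So all the defects can be computed over an algebraic closure $\mathbb F$ of $\operatorname{Frac}\mathcal O$.

We claim that an operator $l$ over $\mathbb F$ preserves $\mathcal A_{Y_j}[\varsigma_j,1]$ if and only if it preserves $\mathcal A_{Y_j}[\varsigma_j,\Psi_j1]$. The condition is linear in $l$, so we may assume that $l$ has coefficients in $\operatorname{Frac}\mathcal O$. The Taylor coefficients $\mathcal E_{g,n}$ of $\mathcal A^{-1}\hat l\mathcal A$ at the two vacua are related by the scaling and translation formulas of §2.1.

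For fixed $g,n$, condition (1) shows that the terms $\mathcal E_{g,n+m}(\,\cdot\,,(zv')^{\otimes m})$ involve only a finite set of coefficients of $l$, independent of $m$. After clearing their denominators, the translation series converges in $\mathcal O$, as in §2.2. The same holds for the inverse translation. This proves the claim.

By Theorem A, the good idempotents of $\tilde X$ correspond under $\Psi$ to the good idempotents of the product of the $\mathcal A_{Y_j}$.

On the $j$th summand, $E\star$ equals $s_j^{(0)}$ plus a matrix independent of all the $s_i^{(0)}$. So different summands have disjoint spectra over $\mathbb F$. Looking at the lowest $z$-coefficient of an off-diagonal block shows that any $P$ commuting with $l_0$ is block diagonal. Such a $P$ is good if and only if each block is good. The maximal ranks therefore add. ∎

**Lemma 6.2.** *For a vector bundle $V$ of rank $c\ge2$ on a smooth projective variety $B$, we have $\delta(\mathbb P(V))=c\,\delta(B)$.*

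*Proof.* Consider
$$B\times\{0\}\ \subset\ B'=B\times\mathbb P^1\ \subset\ X'=\mathbb P(V\oplus\mathcal O_B)\times\mathbb P^1,$$
where $B$ is the zero section. The blowup of $X'$ along the product of the two ideals can be formed in two ways.

One way is to blow up $B$, of codimension $c+1$, and then the strict transform of $B'$, which is isomorphic to $B'$. The other is to blow up $B'$ and then the preimage $\mathbb P(V)$ of $B$, of codimension $2$. Proposition 6.1 gives
$$\delta(X')+c\,\delta(B)+(c-1)\delta(B')=\delta(X')+(c-1)\delta(B')+\delta(\mathbb P(V)).\qquad∎$$

**Proof of Theorem B.** By Bittner's theorem [Bi], $K_0(\mathrm{Var}_{\mathbb C})$ is the abelian group generated by smooth projective varieties, subject to $[\emptyset]=0$ and the blowup relations $[\tilde X]-[D]=[X]-[Z]$. Proposition 6.1 and Lemma 6.2 show that $\delta$ respects these relations. Disconnected centres are blown up one component at a time, and centres of codimension at most one give trivial cases. Finally, $\delta(Y\times\mathbb P^1)=2\delta(Y)$ gives $\delta([\mathbb A^1]x)=\delta(x)$. ∎

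**Proof of Corollary C.**

1. This follows from Proposition 6.1 and $\delta\ge0$.
2. The Białynicki-Birula decomposition [BB] gives $[Y]=\sum_F[F][\mathbb A^{n_F}]$. Hence $\delta(Y)=\sum_F\delta(F)$.
3. The defect of the total space is the number of cells of the fibre times the defect of the base.
4. By weak factorization [AKMW], birational smooth projective varieties of dimension at most three are connected by blowups and blowdowns of points and smooth curves. These centres have $\delta=0$ by [Ko] and [OP]. Also $\delta(\mathbb P^3)=4\delta(\mathrm{pt})=0$.
5. Embed $Y$ in $\mathbb P^n$ with codimension at least two, and apply part 1 to the rational variety $\mathrm{Bl}_Y\mathbb P^n$. ∎

## References

[AKMW] D. Abramovich, K. Karu, K. Matsuki, J. Włodarczyk, *Torification and factorization of birational maps*, J. Amer. Math. Soc. 15 (2002).

[BB] A. Białynicki-Birula, *Some theorems on actions of algebraic groups*, Ann. of Math. 98 (1973).

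[Bi] F. Bittner, *The universal Euler characteristic for varieties of characteristic zero*, Compos. Math. 140 (2004).

[CG] T. Coates, A. Givental, *Quantum Riemann–Roch, Lefschetz and Serre*, Ann. of Math. 165 (2007).

[CGLL] H.-L. Chang, S. Guo, J. Li, W.-P. Li, *The theory of N-mixed-spin-P fields*, Geom. Topol. 25 (2021).

[CGT] T. Coates, A. Givental, H.-H. Tseng, *Virasoro constraints for toric bundles*, Forum Math. Pi 12 (2024).

[Fa] H. Fan, *Chern classes and Gromov–Witten theory of projective bundles*, arXiv:1705.07421.

[FL] H. Fan, Y.-P. Lee, *Towards a quantum Lefschetz hyperplane theorem in all genera*, arXiv:1712.03573.

[G1] A. Givental, *Gromov–Witten invariants and quantization of quadratic Hamiltonians*, Mosc. Math. J. 1 (2001).

[G2] A. Givental, *Symplectic geometry of Frobenius structures*, in Frobenius Manifolds, Aspects Math. E36 (2004).

[Ge] E. Getzler, *The Virasoro conjecture for Gromov–Witten invariants*, Contemp. Math. 241 (1999).

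[GP] T. Graber, R. Pandharipande, *Localization of virtual classes*, Invent. Math. 135 (1999).

[GWY] S. Guo, L. Wu, L. You, *Virasoro operators for relative Gromov–Witten theory*, arXiv:2611.30566.

[HLR] J. Hu, T.-J. Li, Y. Ruan, *Birational cobordism invariance of uniruled symplectic manifolds*, Invent. Math. 172 (2008).

[I1] H. Iritani, *A mirror construction for the big equivariant quantum cohomology of toric manifolds*, Math. Ann. 368 (2017).

[I2] H. Iritani, *Shift operators and toric mirror theorem*, Geom. Topol. 21 (2017).

[I3] H. Iritani, *Quantum cohomology of blowups*, arXiv:2307.13555.

[I4] H. Iritani, *Notes on the decomposition theorem for blowups*, arXiv:2604.10028.

[Ko] M. Kontsevich, *Intersection theory on the moduli space of curves and the matrix Airy function*, Comm. Math. Phys. 147 (1992).

[LY] S. Lee, S. Yun, *Blow-up formulas of Gromov–Witten invariants and virtual cycles under positivity conditions*, arXiv:2609.14553.

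[MM] A. Mustaţă, A. Mustaţă, *Gromov–Witten invariants for varieties with $\mathbb C^*$ action*, arXiv:1505.01471.

[MP] D. Maulik, R. Pandharipande, *A topological view of Gromov–Witten theory*, Topology 45 (2006).

[O1] OpenAI, *Virasoro constraints under projectivization*, preprint, github.com/openai/math (2026).

[O2] OpenAI, *Virasoro constraints for projective complete intersections*, preprint, github.com/openai/math (2026).

[OP] A. Okounkov, R. Pandharipande, *Virasoro constraints for target curves*, Invent. Math. 163 (2006).

[Te] C. Teleman, *The structure of 2D semi-simple field theories*, Invent. Math. 188 (2012).
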